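\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\para}[1]{\par\bigskip\noindent\refstepcounter{thm}{\bf(\thethm) #1}\ }
\newcommand{\step}[2]{\par\medskip\noindent\underline{Step #1} {\bf(#2):}\ }
\newcommand{\pf}{\par\noindent Proof: }
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\cM}{\check{\mathcal M}}
\newcommand{\cG}{\check G}
\newcommand{\cP}{\check P}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\Pb}{\overline{\mathcal P}}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\Sm}{\mathcal S}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\cg}{\check{\mathfrak g}}
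\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Mi}{\mathrm{Mi}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\FM}{\mathsf F}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Fourier--Mukai Duality for the Elliptic Hitchin Fibres of Dual Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

The aim of this paper is to exhibit the geometry behind the $BC$-conjecture of
Ballmann, Weissauer and Weselmann \cite{BWW}. They reduced three series of twisted
fundamental lemmas to an identity between stable orbital integrals on two Langlands dual
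groups:
\begin{gather}\tag{$BC_r$}
O^{st}_u(1,\mathrm{SO}_{2r+1})=O^{st}_v(1,\mathrm{Sp}_{2r}).
\end{gather}
In large residue characteristic this is now a theorem of Ng\^o \cite{N1}, combined with
reductions of Waldspurger \cite{Wa}. The weighted version has been proved by
Halleck-Dub\'e \cite{HD}. Ng\^o reads both sides off from singular Hitchin fibres of the
two groups. He compares the smooth fibres, which are isogenous, and reaches the singular
ones through a support theorem. This gives no geometric relation between the singular
fibres themselves.

\medskip
We will (Cor.~\ref{BC}) prove that over $\C$ these fibres are Fourier--Mukai partners.
The proof is the same for all root systems and gives the following
(Theorems \ref{CM} and \ref{main}).

\medskip\noindent
{\bf Theorem:} {\em Let $G$ be a complex simple group of adjoint type, $\cG$ its dual
group, and $X$ a smooth projective curve of genus at least $2$. Let
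$\M\to\A\leftarrow\cM$ be the two Hitchin fibrations over the elliptic locus. The
Poincar\'e bundle of the smooth fibres extends to a maximal Cohen--Macaulay sheaf on
$\M\times_\A\cM$, which is flat over both factors. It induces equivalences of bounded
derived categories of coherent sheaves}
\[
D^b(\cM)\xrightarrow{\ \sim\ }D^b(\M),\qquad
D^b(\cM_a)\xrightarrow{\ \sim\ }D^b(\M_a)\quad\text{for every }a\in\A .
\]

This is the equivalence conjectured by Donagi and Pantev \cite{DP} as the classical limit
of the geometric Langlands correspondence. We obtain it over the whole elliptic locus,
endoscopic points included, for the following pairs:
\[
\begin{array}{ll}
G&\cG\\ \hline
\mathrm{PGL}_{r+1}&\mathrm{SL}_{r+1}\\
\mathrm{SO}_{2r+1}&\mathrm{Sp}_{2r}\\
\mathrm{PSp}_{2r}&\mathrm{Spin}_{2r+1}\\
\mathrm{PSO}_{2r}&\mathrm{Spin}_{2r}\\
G_2,\ F_4,\ E_6^{ad},\ E_7^{ad},\ E_8\quad&G_2,\ F_4,\ E_6^{sc},\ E_7^{sc},\ E_8 .
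\end{array}
\]
We do not treat non-elliptic fibres or intermediate isogeny types, and we do not give a
new proof of $(BC_r)$.

\medskip
For the smooth fibres the theorem is due to Donagi and Pantev; see also Chen and Zhu
\cite{CZ}. For $\mathrm{GL}_n$ and integral spectral curves it is Arinkin's theorem
\cite{Ar}. That result has been carried over to the first line of the table in \cite{GS},
and beyond the elliptic locus in \cite{MRV}, \cite{To}. Arinkin's construction rests on
spectral curves and on Haiman's theorem about the isospectral Hilbert scheme \cite{Ha}.
For general groups, Arinkin and Fedorov \cite{AF} constructed a fully faithful functor on
an open part of the dual fibration. As far as we know, neither the Cohen--Macaulay
property nor the equivalence was known over the elliptic locus outside type $A$.

\medskip
Our substitute for Haiman's theorem is the quantum Gaudin model in characteristic $p$.
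The idea of obtaining Cohen--Macaulay sheaves from a quantization in characteristic $p$
goes back to \cite{BK}, \cite{BFG}. The relation between the Feigin--Frenkel centre and
the $p$-centre has been studied in \cite{BT}, \cite{ATV}. The last section follows the
method of \cite{BKR}, \cite{Ar}, \cite{AF}. The plan of the proof is explained in
(\ref{outline}).

\section{Hitchin fibrations and the Poincar\'e bundle}

\para{Notations.} $G$ is simple of adjoint type, so $\cG$ is simply connected. We fix dual
Borel pairs $(T,B)$ and $(\check T,\check B)$. We write $\Phi$ for the roots of $G$, $W$
for the Weyl group, $r$ for the rank, and $\g=\fn_-\oplus\ft\oplus\fn$. The Killing form
identifies $\g$ with $\g^*$ and $\ft$ with $\ft^*=\check\ft$. Thus $\g$ and $\cg$ have the
same adjoint quotient $\fc=\ft/W$. We denote both quotient maps by
$\chi=(\chi_1,\dots,\chi_r)$, with $\deg\chi_j=d_j$, and call $\chi(\phi)$ the
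{\em characteristic} of $\phi$. We put $\disc=\prod_{\alpha\in\Phi}\alpha$. An element is
{\em regular} if its centralizer has dimension $r$. We abbreviate ``maximal
Cohen--Macaulay'' to MCM.

\para{The fibrations.} Let $X$ be a smooth connected projective curve of genus $g\ge2$
over $\C$, with a fixed square root of $K_X$. A point $a\in\bigoplus_jH^0(X,K_X^{d_j})$
defines a cameral cover $\tilde X_a\to X$. We call $a$ {\em elliptic} (anisotropic in
\cite{N1}) if this cover is generically \'etale and its monodromy group fixes no non-zero
vector of $\ft$. The elliptic points form an open set $\A$, whose dimension we denote by
$n$. It contains the open set $\A^\diamond$ on which $\tilde X_a$ is smooth.

Let $\M\to\A$ be the stack of $G$-Higgs bundles with characteristic in $\A$. The Picard
stack $P$ of torsors under the regular centralizer acts on $\M$. The Kostant section $1$
identifies $P$ with the open substack of {\em regular} Higgs bundles, those whose Higgs
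field is regular at every point of $X$. Let $P_a^\aff$ be the largest connected affine
subgroup of the group variety underlying $P_a$, and let $\delta(a)$ be its dimension. The
corresponding objects for $\cG$ carry a check. We put
\[ Y=\M\times_\A\cM . \]

\para{Known properties.}\label{facts} The following holds for $G$ and for $\cG$. See
\cite{Fa} and \cite[4.8--4.17, 6.1--6.3]{N1}. For the case of the canonical bundle, and
for the estimate in (c), see \cite{N2}, \cite{AF}, \cite{CFFM}.
\begin{itemize}
\item[(a)] $\M$ is a smooth symplectic Deligne--Mumford stack of dimension $2n$, proper
and flat over $\A$. It is a quotient stack with quasi-projective coarse space. Its
components $\M^i$ are indexed by $\pi_1(G)$ and have connected fibres $\M^i_a$.
\item[(b)] $P$ is smooth and of finite type over $\A$. It is dense in every fibre $\M_a$,
which is therefore reduced, and $P_a=\M_a$ if $\delta(a)=0$. A point $E\in P_a$ induces a
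$T$-bundle $E_T$ on $\tilde X_a$. The pull-back of $E_T$ to the normalization determines
$E$ up to finitely many cosets of $P_a^\aff$.
\item[(c)] $\delta(a)$ is the same for $G$ and $\cG$ and is a sum of local contributions.
The set $\{\delta\ge l\}$ has codimension at least $l$.
\item[(d)] If $\pi_0(P_a)\ne\pi_1(G)$, then $a$ comes from an endoscopic group $H\ne G$,
and $\delta(a)\ge(g-1)(\dim G-\dim H)\ge2$.
\item[(e)] Two points of $\M_a$ which are isomorphic on every formal disc of $X$ lie in
the same $P_a$-orbit.
\end{itemize}

For $\lambda\in X_*(T)=X^*(\check T)$ and a smooth point $\tilde x$ of $\tilde X_a$, the
norm of the $T$-bundle $\OO(\tilde x)^\lambda$ is a point $\AJ_\lambda(\tilde x)\in P_a$.

\begin{thm}[\cite{DP}, {\cite[\S3]{CZ}}]\label{DP}
Over $\A^\diamond$ there is a bimultiplicative line bundle $\PP$ on $P\times_\A\cP$ whose
integral transform is an equivalence. There are isomorphisms
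$(\AJ_\lambda\times\mathrm{id})^*\PP\cong\lambda(\check E_{\check T})$, compatible with
the trivializations along $\check1$. The generic automorphism group of $\cM$ is $Z(\cG)$.
It acts on $\PP$ by pairwise different characters over the different components $\M^i$.
\end{thm}

\para{The extension $\Pb$.} The stack $Y$ is a local complete intersection. It is smooth
at $(E,\check E)$ if $E$ or $\check E$ is regular. By (\ref{facts})(b),(c) its singular
locus has codimension at least $3$, so $Y$ is normal. At the generic point $a$ of a
divisor of $\A$ we have $\delta(a)\le1$. By (\ref{facts})(b),(d) the fibres $\cM_a$ and
$\M_a^i$ are then geometrically integral. Hence every divisor of $Y$ which lies over
$\A\setminus\A^\diamond$ is pulled back from $\M$. Therefore $\PP$ has a unique extension
$\Pb$ to a reflexive sheaf of rank one on $Y$ such that the trivialization along
$\M\times\check1$ extends. It is invertible on $P\times_\A\cM$ and on $\M\times_\A\cP$.

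\begin{lemma}\label{square}
Over all of $\A$ we have the following isomorphisms of sheaves.
\begin{itemize}
\item[(a)] $\Pb_{bE,\check E}\cong\Pb_{b,\check E}\otimes\Pb_{E,\check E}$ on
$P\times_\A Y$, and
$\Pb_{E,\check b\check E}\cong\Pb_{E,\check b}\otimes\Pb_{E,\check E}$ on $\cP\times_\A Y$.
\item[(b)] $(\AJ_\lambda\times\mathrm{id})^*\Pb\cong\lambda(\check E_{\check T})$ on
$\tilde X^{sm}\times_\A\cP$, where $\tilde X^{sm}$ is the smooth locus of the family of
cameral curves.
\end{itemize}
\end{lemma}
\pf The action maps are smooth, so all these sheaves are reflexive. The isomorphisms exist
over $\A^\diamond$. Their divisors of zeros and poles do not depend on the variables
$\check b,\check E$, because $\cM_a$ is integral in codimension one. Setting these
variables equal to $\check1$ shows that the divisors vanish. \qed

\section{Local Higgs fields}

In this section $k$ is algebraically closed, of characteristic zero or large in terms of
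$G$, and $R$ is a complete local Noetherian $k$-algebra with residue field $k$. A
{\em local Higgs field} is an element of $\g(R[[\tau]])$, considered up to conjugation.
The first three lemmas apply to $\cG$ as well.

\begin{lemma}\label{glue}
Let $(E,\phi)$ be a Higgs bundle on a smooth projective curve $C/k$, twisted by any line
bundle, with generically regular semisimple characteristic $a$. Let $\phi$ be regular
outside a finite set $S\ne\emptyset$, and let $a_R$ be a deformation of $a$. Consider
deformations with characteristic $a_R$ over Artinian $R$-algebras. Restriction from the
groupoid of deformations of $(E,\phi)$ to the groupoid of deformations of the local Higgs
fields at $S$ is formally smooth.
\end{lemma}
\pf On $C\setminus S$ and on the punctured discs, regular Higgs bundles of given
characteristic form a gerbe under a smooth commutative group scheme. These schemes are
affine, so objects and isomorphisms lift along nilpotent thickenings. Glue the lift on
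$C\setminus S$ to the given local lifts. \qed

\medskip
By \cite{Sch} the local groupoid has a hull. The deformation ring of $(E,\phi)$ over $R$
is thus a power series ring over this hull, compatibly with the local Higgs fields.

\begin{lemma}\label{flow}
Let $\Lambda$ be a $k$-algebra which is complete for an ideal $I$. Let
$a,a'\in\fc(\Lambda)$ be such that $d=\disc(a)$ is not a zero divisor and
$a'\equiv a\bmod d^2I$. There is a $G(\Lambda)$-equivariant bijection
$\phi\mapsto\phi'$ from the elements of $\g(\Lambda)$ with characteristic $a$ to those
with characteristic $a'$. It is functorial in $\Lambda$, and $\phi'\equiv\phi\bmod d$.
\end{lemma}
\pf The gradients $\nabla_j$ of the $\chi_j$ form a basis, over $k[\fc]$, of the
equivariant polynomial maps $\g\to\g$. If $\chi(\phi)=a$ and $z\in\Lambda^r$, then
\[
\chi\Bigl(\phi+d\sum z_j\nabla_j(\phi)\Bigr)=a+d\,A(a)z+d^2Q(a,z),
\]
where $Q$ has order at least $2$ in $z$. Restriction to $\ft$ shows that $\det A$ is a
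non-zero constant times $\disc$. So there is a matrix $A'$ with $AA'=A'A=d$. Write
$a'=a+d^2b$. The right hand side equals $a'$ if and only if $z+A'Q(a,z)=A'b$. This
equation has a unique solution with entries in $I$, and the solution does not depend on
$\phi$. It defines $\phi'$. The composite with the analogous map from $a'$ to $a$ has the
same shape, with $b=0$. By uniqueness it is the identity. The same holds in the other
order. \qed

\para{Nodes.} We say that $a\in\fc(k[[\tau]])$ has a {\em node of type $\alpha$} if
$\disc(a)$ vanishes to order $2$ and $a(0)$ is the image of a point of $\ft$ on which
exactly the roots $\pm\alpha$ vanish. The type is a $W$-orbit of roots. A node contributes
$1$ to $\delta$. A deformation $a_R$ lifts uniquely to $\ft/s_\alpha$ near this point, and
by Weierstrass preparation
\[
\alpha^2(a_R)=4w^2(\sigma^2+s),\qquad \sigma=\tau-c,\quad c,s\in\mathfrak m_R,\quad
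w\in R[[\tau]]^\times .
\]
A local Higgs field $\phi$ with characteristic $a_R$ can be conjugated into the Levi
subalgebra $\mathfrak z\oplus\mathfrak{sl}_2$ of $\alpha$. Its $\mathfrak z$-component is
determined by $a_R$.

\begin{lemma}\label{node}
Suppose that the reduction of $\phi$ modulo $\mathfrak m_R$ is not regular at $\tau=0$.
\begin{itemize}
\item[(a)] The $\mathfrak{sl}_2$-component of $\phi$ is conjugate to
\[
w\begin{pmatrix}\sigma&u\\ v&-\sigma\end{pmatrix},\qquad u,v\in\mathfrak m_R,\quad uv=s .
\]
The hull of the deformations with characteristic $a_R$ is $R[[u,v]]/(uv-s)$.
\item[(b)] Given the sign of $w$, the elements $u$ and $v$ are determined up to units by
the conjugacy class of $\phi$ over any local, faithfully flat algebra $\Lambda$ over
$R[[\tau]]/(\sigma^2+s)$.
\end{itemize}
\end{lemma}
\pf (a) After division by $w$, the reduction vanishes at $\tau=0$ and has determinant
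$-\tau^2$. So it is conjugate to $\tau H$, where $H=\mathrm{diag}(1,-1)$. The image of
$\ad(\tau H)$ consists of the off-diagonal matrices divisible by $\tau$. By successive
approximation we can make the off-diagonal entries constant, and we can do so extending a
given normalization over a quotient of $R$. The diagonal entry $A$ then satisfies
$(A-\sigma)(A+\sigma)=s-uv$. Weierstrass division gives $A=\sigma$ and $s=uv$. The family
is versal by construction, and $u,v$ are invariants of first order deformations.

(b) Let $x\in G(\Lambda)$ conjugate the form $(u,v)$ to the form $(\tilde u,\tilde v)$.
Then $x$ lies in the Levi subgroup, and its image in $\mathrm{PGL}_2$ is diagonal modulo
the maximal ideal. The upper right entries give
$x_{11}u\equiv x_{22}\tilde u\bmod\sigma$. Now $\Lambda/\sigma$ is faithfully flat over
$R/(s)$, and $s$ lies in both $(u)$ and $(\tilde u)$. Hence $(u)=(\tilde u)$, and likewise
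$(v)=(\tilde v)$. \qed

\para{Conifold points.} Let $\check\phi$ be a local Higgs field for $\cG$ with the same
characteristic, also with non-regular reduction. As a function on $\check\ft=\ft$, the
coroot $\alpha^\vee$ is a constant multiple of $\alpha$. We normalize $\check\phi$ with
the same multiple of $w$ and obtain $u',v'$ with $uv=u'v'$. Define modules
\begin{gather}\label{S}
\Sm^+=\coker\begin{pmatrix}u&v'\\u'&v\end{pmatrix},\qquad
\Sm^-=\coker\begin{pmatrix}u&u'\\v'&v\end{pmatrix},\qquad \Sm^0=R .
\end{gather}
Changing the sign of $w$ exchanges $u$ with $v$ and $u'$ with $v'$. This does not change
$\Sm^+$ or $\Sm^-$.

We call a point of a family of such pairs a {\em conifold point} if its completed local
ring is a power series ring over $k[[u,v,u',v']]/(uv-u'v')$. At a non-closed point we
first enlarge $k$ to an algebraic closure of the residue field. The class group of this
ring is $\mathbb Z$. It is generated by $\Sm^+\cong(v,v')$, and the inverse class is
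$\Sm^-\cong(v,u')$. The only MCM modules of rank one are $\Sm^0,\Sm^+,\Sm^-$
\cite[\S\S8, 9]{BV}.

\begin{lemma}\label{para}
Let $\FF,\FF'$ be reflexive modules of rank one over a normal local complete intersection.
If they have the same class at every prime of height at most $3$, then $\FF\cong\FF'$.
\end{lemma}
\pf Suppose that $\Hom(\FF,\FF')$ is not free, and localize at a minimal prime of its
non-free locus. This prime has height at least $4$. A complete intersection of dimension
at least $4$ is parafactorial \cite[XI, 3.13]{SGA2}. So the module is trivial on the
punctured spectrum. Being reflexive it is free, a contradiction. \qed

\begin{prop}\label{classP}
There are a closed subset of $\A$ of codimension at least $2$ and a sign $\varepsilon$
with the following property. Let $a$ lie outside this subset, and let $E\in\M_a$ and
$\check E\in\cM_a$ be non-regular. Then $E$ and $\check E$ are non-regular at exactly one
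point of $X$, which is a node. Moreover $(E,\check E)$ is a conifold point of $Y$, and
$\Pb$ has class $\Sm^\varepsilon$ there.
\end{prop}
In particular this describes all singular points of $Y$ of codimension $3$.

\pf Let a Higgs field with characteristic $a$ be non-regular at $x\in X$. Let $l\ge1$ be
the codimension of the stratum of $\fc$ which contains $a(x)$. A fibre of $\chi$ consists
of finitely many orbits, and $d\chi$ is not surjective along the non-regular ones. So the
$1$-jet of $a$ at $x$ lies in a subset of codimension at least $l+1$. For $l=1$ the
condition is that $\disc(a)$ vanishes to order at least $2$. Thus, if $x$ is not a node,
the $2$-jet of $a$ at $x$ lies in a subset of codimension at least $3$. By Riemann--Roch
all $2$-jets at $x$ come from global sections. The only exceptions are the six
Weierstrass points when $g=2$, where one obtains a hyperplane. So the $a$ with such a
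point $x$ form a set of codimension at least $2$. We remove its closure and the set
$\{\delta\ge2\}$. Then there is exactly one node. By Lemmas \ref{glue} and \ref{node},
$\M$ has the local equation $uv=s$ over $\A$. As $\M$ is smooth, $s$ is a local coordinate
on $\A$. Hence $(E,\check E)$ is a conifold point.

The non-regular points of $\M_a$ form one $P_a$-orbit by (\ref{facts})(e). By Lemma
\ref{square}(a) it suffices to compute the class for one of them. Near a point above the
node the cameral curve has the equation $\zeta^2=\sigma^2+s$, where $\alpha=2w\zeta$.
Since $G$ is adjoint, there is $\lambda\in X_*(T)$ with $\langle\alpha,\lambda\rangle=1$.
It is minuscule for the Levi subgroup of $\alpha$. For $\tilde x=(\sigma_0,\zeta_0)$, the
point $\AJ_\lambda(\tilde x)$ is the Hecke modification of type $\lambda$ of the Kostant
section along the eigenline belonging to $\tilde x$. The Kostant section is regular, so
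this eigenline is also defined at the node. Thus $\AJ_\lambda$ extends to the node as a
map to $\M$. On the spectral curve of the $\mathfrak{sl}_2$-component, the modification
replaces the structure sheaf by the dual of the ideal $(\sigma-\sigma_0,\zeta-\zeta_0)$.
On this module $\zeta$ acts by
\[
\begin{pmatrix}\zeta_0&\sigma-\sigma_0\\ \sigma+\sigma_0&-\zeta_0\end{pmatrix},
\quad\text{which is conjugate to}\quad
\begin{pmatrix}\sigma&\zeta_0+\sigma_0\\ \zeta_0-\sigma_0&-\sigma\end{pmatrix}.
\]
So $u=\zeta_0+\sigma_0$ and $v=\zeta_0-\sigma_0$ along $\AJ_\lambda$. Therefore pull-back
by $\AJ_\lambda\times\mathrm{id}$ preserves the class.

On the dual side, $\lambda$ is a weight of a two-dimensional representation of the Levi
subgroup of $\alpha^\vee$. For regular $\check E$, the line $\lambda(\check E_{\check T})$
is the corresponding eigenline of the Higgs field, up to a line bundle from the cameral
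curve. This eigenline is
\[
\coker\begin{pmatrix}\sigma_0-\zeta_0&u'\\ v'&-\sigma_0-\zeta_0\end{pmatrix}
=\coker\begin{pmatrix}-v&u'\\ v'&-u\end{pmatrix}\cong\Sm^+ .
\]
Lemma \ref{square}(b) applies outside codimension $2$, so $\Pb$ has class $\Sm^+$. With
the opposite sign convention in Theorem \ref{DP} we get $\Sm^-$. In either case the
computation is the same for all points and all types of nodes. \qed

\para{Strategy.}\label{outline} By Lemma \ref{para} and Proposition \ref{classP}, $\Pb$ is
MCM at a point as soon as the completed local ring carries {\em some} MCM module of rank
one with class $\Sm^+$ at all its conifold points. By Lemmas \ref{glue} and \ref{flow}
this is a question about finite jets of local Higgs fields, so we may change the curve.
We may also reduce modulo $p$. Then every local Higgs field for $\cG$ is the
$p$-curvature of an oper (Section 3). On the space of pairs of a polynomial Higgs field
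and a polynomial oper, a module is provided by an enveloping algebra. It is MCM because it
is free over its $p$-centre, and we compute its class in Section 4. Section 5 transports
it to $Y$. In Section 6 the equivalence follows from the MCM property and a dimension
estimate.

\section{Opers in characteristic $p$}

\para{Notations.} In Sections 3 and 4, $k$ is algebraically closed of characteristic $p$,
large in terms of $G$. We put $\tau=t^p$ and $\partial=\partial_t$. Let
$f=\sum f_i\in\check\fn_-$ be the principal nilpotent element. Let $q_1,\dots,q_r\in\cg$
be highest weight vectors for the principal $\mathfrak{sl}_2$, with $q_j$ of principal
degree $d_j-1$. We normalize $\chi_j$, over $\F_p$, by $\chi_j(f+\sum y_iq_i)=y_j$. An
{\em oper} over a $k$-algebra $R$ is a connection
\[
\partial+f+\sum_j y_j(t)q_j,\qquad y_j=\sum_{l\ge0}y_{j,l}t^l\in R[[t]] .
\]
We put $\Op=\Spec k[y_{j,l}]$. For $h\in\check\ft[[t]]$, the connection $\partial+f+h$ is
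equivalent under $\check N[[t]]$ to a unique oper $\Mi(h)$, its Miura transform.

\para{The Higgs field of a connection.}\label{cartier} This is a local form of the
correspondence in \cite{OV}, \cite{CZ2}. Let $\nabla$ be a $\cG$-connection over $R[[t]]$
with $p$-curvature $\psi$. Put $\Theta=\sum_{l\ge0}t^{p^{l+1}-1}\psi^{[p^l]}$. The elements
$\psi^{[p^l]}$ are horizontal and commute. So the $p$-curvature of $\nabla+\Theta$ is
\[
\psi+\sum_{l\ge0}t^{p^{l+2}-p}\psi^{[p^{l+1}]}-\sum_{l\ge0}t^{p^{l+1}-p}\psi^{[p^l]}=0 ,
\]
and $\psi$ is horizontal for $\nabla+\Theta$. Cartier descent gives a $\cG$-torsor over
$R[[\tau]]$ with a Higgs field whose pull-back is $\psi$. We call it the {\em Higgs field
of $\nabla$}. The construction respects reductions to $\check B_-$. At a point $\tau=c$ we
apply it with the coordinate $t-c^{1/p}$. By Lemma \ref{node}(b), the functions $u',v'$ at
a node are determined up to units by $\psi$ alone.

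\begin{prop}\label{oper}
There is a morphism $\eta:\Op\to\cg[[\tau]]$ such that $\eta(y)$ is the Higgs field of $y$
in a suitable trivialization. The coefficients of $\eta$ are part of a system of
polynomial coordinates on $\Op$. In particular $\eta$ is formally smooth and is surjective
on $R$-points for every $R$.
\end{prop}
\pf Give $y_{j,l}$ the degree $d_j+l$. The corresponding action of $\mathbb G_m$ is the
rescaling of $t$, combined with the principal cocharacter. The torsor of (\ref{cartier})
for the universal oper is equivariant and is trivialized at $\tau=0$. Since $\mathbb G_m$
is linearly reductive, we can extend this trivialization equivariantly, order by order in
$\tau$. This defines $\eta$. The coefficient of $\tau^l$ in principal degree $i$ is
homogeneous of degree $p(l+1)+i>0$.

It therefore suffices to show that the linear parts of these coefficients are independent.
At the origin the oper is $\partial+f$. It has $p$-curvature zero and the horizontal frame
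$\exp(-tf)$. In this frame the linear part of the $p$-curvature is
\[
\partial^{p-1}\sum_jy_j(t)\exp(t\ad f)\,q_j
=-\sum_{l,j,i}\frac{y_{j,\,pl+p-1-i}}{i!}\,(\ad f)^iq_j\;\tau^l .
\]
The vectors $(\ad f)^iq_j$ with $0\le i\le2d_j-2$ form a basis of $\cg$. Since
$2d_j-2<p$, the variables which occur are pairwise different. \qed

\para{Polynomial opers.} Fix a regular $\mu\in\ft(\F_p)$ and an even integer $N\ge4p$. We
consider four affine spaces of polynomials, in which the dots stand for terms of lower
degree:
\begin{align*}
\M_N&=\{\phi=\mu\tau^N+\dots\in\g[\tau]\},&
\A_N&=\{(a_j=\chi_j(\mu)\tau^{Nd_j}+\dots)_j\},\\
\HH_N&=\{h=\mu t^N+\dots\in\check\ft[t]\},&
\Op_N&=\{(y_j=\chi_j(\mu)t^{Nd_j}+\dots)_j\}.
\end{align*}
The characteristic maps $\M_N$ to $\A_N$, and $\Mi$ maps $\HH_N$ to $\Op_N$. We have
$\dim\M_N-\dim\A_N=N|\Phi|/2$. For any oper $y$ with $p$-curvature $\psi$ we put
$\pi(y)=\chi(\psi)$. This is horizontal, hence a series in $\tau$.

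\begin{lemma}\label{opN}
\ \begin{itemize}
\item[(a)] $\pi$ restricts to a finite flat map $\Op_N\to\A_N$ of degree $p^{\dim\A_N}$.
\item[(b)] Let $y\in\Op_N$, and let $\pi(y)$ have a node at $c$. If the Higgs field of $y$
is regular at $c$, then $ds\ne0$ at $y$. Otherwise $du'$ and $dv'$ are independent at $y$.
\item[(c)] Let $\Sigma_\alpha$ be the set of pairs $(y,c)$ for which $c$ is a node of type
$\alpha$ and the Higgs field of $y$ is not regular at $c$. Then $\Sigma_\alpha$ is
irreducible, and its image in $\A_N$ has codimension $2$.
\end{itemize}
\end{lemma}
\pf (a) The component $\pi_j(y)$ is a differential polynomial in the $y_i$. It is
homogeneous of weight $pd_j$ if $\partial^ly_i$ has weight $d_i+l$. Its part without
derivatives is $\chi_j((f+\sum y_iq_i)^{[p]})=y_j^p$. This gives the degree and the
leading coefficient of $\pi_j(y)$. It also shows that the coefficient of $\tau^l$ is
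$y_{j,l}^p$ plus terms of lower degree, for the grading $\deg y_{i,l}=d_i$. So the
monomials with all exponents less than $p$ form a basis.

(b) By Proposition \ref{oper}, every first order deformation of the local Higgs field
comes from a deformation of the formal oper. Modulo $(\tau-c)^4$ the latter is realized in
$\Op_N$, and the $p$-curvature modulo $(\tau-c)^4$ depends only on the oper modulo
$(\tau-c)^4$. So we can prescribe $s$ to first order in the first case. In the second case
we can prescribe $(u',v')$ up to units, by Lemma \ref{node}(b).

(c) By translation we may fix $c=0$. The map $y\mapsto\psi(0)$ involves only the $y_{j,l}$
with $l<p$. By the proof of Proposition \ref{oper} it is the projection from the product
of $\cg$ with an affine space. Our set is open in the inverse image of the variety of
semisimple elements whose centralizer is conjugate to the Levi subgroup of $\alpha^\vee$.
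This variety is irreducible of codimension $3$. Now let $c$ vary and use (a). \qed

\medskip
For $h\in\HH_N$ define $\gamma=\gamma_h\in\ft[\tau]$ by
$\gamma(t^p)=h^{[p]}+\partial^{p-1}h$. The $p$-curvature of $\partial+f+h$ lies in
$\gamma+\check\fn_-$, so $\pi(\Mi(h))=\chi(\gamma)$. The map $h\mapsto\gamma_h$ is finite
and injective.

\begin{lemma}\label{special}
For every simple root $\alpha$ there is $h\in\HH_N$ with the following properties.
\begin{itemize}
\item[(a)] All zeros of $\disc\chi(\gamma)$ are nodes, and $0$ is a node with
$\alpha(\gamma(0))=0$.
\item[(b)] The Higgs field of $\Mi(h)$ is non-regular at $0$ and at no other point.
\item[(c)] For the node at $0$, choose $w$ such that $\alpha(\gamma)=2w\sigma$. Then
$u'=0$ and $v'\ne0$ in the completed local ring of $\HH_N$ at $h$.
\end{itemize}
\end{lemma}
\pf The $f_i$-component of the $p$-curvature is
$F_i=(\partial-\alpha_i^\vee(h))^{p-1}\,1$. The $p$-curvature is regular at a point where
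all $F_i$ are non-zero. At a point where only $\pm\alpha$ vanish on $\gamma$, it is
regular if and only if $F_\alpha\ne0$.

Let $h_0,h_1,\dots$ be the Taylor coefficients of $h$ at some point. At this point $F_i$
is a non-zero multiple of $\alpha_i^\vee(h_{p-2})$ plus a polynomial in earlier
coefficients. Moreover $\gamma=h_0^{[p]}-h_{p-1}$ and
$d\gamma/d\tau=h_1^{[p]}-h_{2p-1}$. So these values are part of a coordinate system on the
space of $(h_0,\dots,h_{2p-1})$. As $N\ge4p$, the values at two different points are
independent.

Take $h$ general subject to $\alpha(\gamma(0))=F_\alpha(0)=0$. At a point $c\ne0$, each of
the following conditions has codimension $2$: two positive roots vanish on $\gamma$; a
root has a double zero; a root and some $F_i$ vanish. So none of them occurs, and we get
(a) and (b). In (c) we have $u'=0$ because the Higgs field is lower triangular with
diagonal $\gamma$. We have $v'\ne0$ because $F_\alpha(0)$ can be varied while
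$\alpha(\gamma(0))$ stays zero. \qed

\section{The Gaudin module}

\para{Notations.} Let $U=U(t^{-1}\g[t^{-1}])$. As a vector space it is the vacuum module
of the affine Lie algebra at the critical level, so $G[[t]]$ acts on it. Put
$x[l]=xt^l$ and $x(t)=\sum_{l\ge0}x[-l-1]t^l$. Let $U\fn$ be the left ideal generated by
$t^{-1}\fn[t^{-1}]$. Reduction modulo $U\fn$ is a homomorphism $\HC$ from the elements of
$T$-weight zero to $U(t^{-1}\ft[t^{-1}])$. We regard the latter algebra as the ring of
functions of $h\in\check\ft[[t]]$, by $\langle h,x\rangle=x(t)$.

\begin{thm}[Feigin--Frenkel]\label{FFthm}
Over $\mathbb Q$, the $G[[t]]$-invariant vectors form a commutative subalgebra of $U$. It
contains the coefficients of series $S(t)=(S_1(t),\dots,S_r(t))$ such that
$\HC(S(t))=\Mi(h)$. Each $S_j(t)$ is a non-commutative polynomial in the derivatives
$\partial^lx(t)$. It is homogeneous of weight $d_j$ if $\partial^lx(t)$ has weight $l+1$.
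\end{thm}
\pf See \cite{FF}, \cite[Ch.~8]{Fr}, \cite[Ch.~13]{Mo}. \qed

\medskip
Only finitely many denominators occur, so we can reduce the $S_j(t)$ modulo $p$. The
elements $\xi(x)=x^p-x^{[p]}$ are central in $U$, where $x[l]^{[p]}=x^{[p]}[pl]$. Define a
$\g^*$-valued series $\phi(\tau)$ with central coefficients by
\[
\langle\phi(\tau),x\rangle=\sum_{l\ge0}\xi(x[-l-1])\,\tau^l,\qquad x\in\g(\F_p).
\]

\begin{lemma}\label{centres}
In $U[[\tau]]$ we have $\chi(\phi(\tau))=\pi(S(t))$.
\end{lemma}
\pf We first show that the coefficients of both sides are $G[[t]]$-invariant. On the
right they are reductions of invariant vectors. For the left side (compare \cite{ATV}),
note that the affine Lie algebra is the Lie algebra of the determinant central extension
of $G((t))$. So its $p$-map commutes with the adjoint action. The operator $\xi(x)$ on the
vacuum module is zero for $x\in\g[[t]]$. It is also zero for the central generator,
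because the critical level lies in $\F_p$. Hence $\xi$ induces an equivariant map from the
Frobenius twist of $\mathrm{Sym}(\g((t))/\g[[t]])=\OO(\g^*[[t]])$ to $U$. The coefficients
of $\chi(\phi(\tau))$ are images of invariants under this map.

The symbol of an invariant vector is an invariant function on $\g^*[[t]]$. It is
determined by its restriction to $\ft^*[[t]]$, since the jets with regular semisimple
constant term are dense. So $\HC$ is injective on invariant vectors. For
$x\in\ft(\F_p)$ we have
\[
\sum_l\bigl(x[-l-1]^p-x[-p(l+1)]\bigr)t^{pl}=x(t)^p+\partial^{p-1}x(t)
=\langle\gamma_h,x\rangle .
\]
Thus $\HC$ sends the left side to $\chi(\gamma_h)$. It sends the right side to
$\pi(\Mi(h))=\chi(\gamma_h)$. \qed

\para{The module $U_N$.} Let $U_N$ be the quotient of $U$ by the relations
$x[-N-1]=\langle\mu,x\rangle$ and $x[-l]=0$ for $l>N+1$. This is the algebra of an
irregular Gaudin model \cite{FFT}. In $U_N$ the series $x(t)$ becomes a polynomial with
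leading term $\langle\mu,x\rangle t^N$. Therefore $\phi(\tau)$ defines a central
homomorphism $\OO(\M_N)\to U_N$. By the PBW theorem, $U_N$ is free of rank
$p^{\dim\M_N}$ over $\OO(\M_N)$. By the homogeneity in Theorem \ref{FFthm}, $S(t)$ defines
a homomorphism $\OO(\Op_N)\to U_N$. By Lemma \ref{centres}, right multiplication makes
$U_N$ a module over
\[
\RR=\OO(\M_N\times_{\A_N}\Op_N).
\]
The ring $\RR$ is a complete intersection, finite and free over $\OO(\M_N)$.

\begin{lemma}\label{MN}
\ \begin{itemize}
\item[(a)] $\M_N\to\A_N$ is flat. The everywhere regular $\phi$ are dense in each fibre,
and the map is smooth at these points.
\item[(b)] Let $a$ lie outside a certain closed subset of codimension at least $N$. Then
the fibre over $a$ is integral. If $c$ is a node of $a$, the set of $\phi$ in the fibre
which are non-regular exactly at $c$ is irreducible.
\item[(c)] Let $a\in\A_N$, and let $\phi_i$ be local Higgs fields with characteristic $a$
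at finitely many points $c_i$. There is $\phi\in\M_N$ with characteristic $a$ which is
conjugate to $\phi_i$ at $c_i$ and regular at all other points.
\end{itemize}
\end{lemma}
\pf Here we replace $G$ by its simply connected cover. Consider the Hitchin stack for
$\mathbb P^1$ and $\OO(N)$, restricted to $\A_N$. Then $[\M_N/T]$ is its open substack
where the bundle is trivial. So (a) follows from \cite[4.3, 4.16]{N1}. The Picard stack
$P_a$ is connected unless $a$ comes from an endoscopic group $H\ne G$
\cite[4.10, 6.3]{N1}. This is a condition of codimension $N(\dim G-\dim H)/2\ge N$. The
Higgs bundles which are non-regular exactly at a given node form one $P_a$-orbit, by
Lemma \ref{node} and the product formula \cite[4.15]{N1}. This gives (b).

For (c), glue the $\phi_i$ to the Kostant section on $\mathbb A^1$. This is possible
because tori over $k((\tau))$ have trivial $H^1$. The resulting bundle on $\mathbb A^1$ is
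trivial, so we get $\phi\in\g[\tau]$, of unknown degree. Over $k((\tau^{-1}))$ we have
$\phi=\Ad(x)\gamma$ with $\gamma\in\mu\tau^N+\tau^{N-1}\ft[[\tau^{-1}]]$. By the Birkhoff
decomposition, $x\in G[\tau]\,\tau^\lambda I$ for some $\lambda\in X_*(T)$, where
$I\subset G[[\tau^{-1}]]$ is an Iwahori subgroup. The factorization of $I$ into affine
root subgroups shows that $\tau^\lambda I\tau^{-\lambda}\subset G[\tau]\,G[[\tau^{-1}]]$.
So $x=x_1x_2\tau^\lambda$ with $x_1\in G[\tau]$ and $x_2\in G[[\tau^{-1}]]$. Then
$\Ad(x_1^{-1})\phi=\Ad(x_2)\gamma$ is a polynomial of degree $N$. Its leading coefficient
is conjugate to $\mu$, and a constant conjugation moves it into $\M_N$. \qed

\begin{prop}\label{rankone}
Put $m=p^{N|\Phi|/2}$. The $\RR$-module $U_N$ is MCM of rank $m$ and is flat over
$\Op_N$. For every closed point $z$ there is a module $\FF_z$ of rank one over the
completion $\hat\RR_z$ such that $U_N\otimes_\RR\hat\RR_z\cong\FF_z^{\oplus m}$.
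\end{prop}
\pf The module is MCM because it is free over $\OO(\M_N)$. By Lemma \ref{MN}, $\RR$ is
flat over the smooth variety $\Op_N$, with integral generic fibre. Hence $U_N$ is flat
over $\Op_N$, and $\RR$ is a domain. The rank of $U_N$ is $p^{\dim\M_N-\dim\A_N}=m$.

Let $z$ lie over $\phi\in\M_N$, and let $\hat U$ be the completion of $U_N$ at $\phi$. Its
simple modules are modules with a fixed $p$-character over the Lie algebra
$\mathfrak q=t^{-1}\g[t^{-1}]/t^{-N-2}\g[t^{-1}]$, whose $p$-map is nilpotent. For such a
Lie algebra there is exactly one simple module with given $p$-character, and it is induced
from a character $\lambda$ of a restricted subalgebra $\mathfrak p$ (\cite{VK}, \cite{Ja}).

The centre $t^{-N-1}\g$ acts by $\mu$. So it lies in $\mathfrak p$, and $\lambda=\mu$ on
it. Extend $\lambda$ linearly to $\mathfrak q$. On the sum of the spaces $t^{-i}\g$ with
$1\le i\le N$, the form $\lambda([\ ,\ ])$ is block triangular. Its $N$ antidiagonal
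blocks are $\mu([\ ,\ ])$, so its rank is at least $N|\Phi|$. As $\mathfrak p$ is
isotropic, the simple module has dimension $m'\ge m$.

The right $\hat U$-module $\hat U$ is the sum of $m'$ copies of the projective cover of
the simple right module, which also has dimension $m'$. Passing to the direct factor at
$z$ gives $U_N\otimes\hat\RR_z\cong\FF_z^{\oplus m'}$. Comparison of ranks forces $m'=m$
and shows that $\FF_z$ has rank one. \qed

\medskip
Let $\mathcal C_\alpha\subset\Spec\RR$ be the set of pairs $(\phi,y)$ such that $\phi$ is
non-regular at exactly one point $c$, and $(y,c)\in\Sigma_\alpha$.

\begin{thm}\label{classU}
Every point $z\in\mathcal C_\alpha$ is a conifold point, and $\FF_z\cong\Sm^+$.
\end{thm}
\pf \step1{The class is constant} The first assertion follows from Lemmas \ref{glue},
\ref{node} and \ref{opN}(b). The same lemmas show that $\mathcal C_\alpha$ is locally
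given by $u=v=u'=v'=0$ and that $\mathcal C_\alpha\to\Sigma_\alpha$ is open. By Lemmas
\ref{opN}(c) and \ref{MN}(b), its base and its general fibres are irreducible. So
$\mathcal C_\alpha$ is irreducible. Since $\FF_z$ is MCM, we have $\FF_z\cong\Sm^e$ with
$e\in\{0,+,-\}$. The class $e$ can be read off from $U_N$ at the generic point of
$\mathcal C_\alpha$. Hence it does not depend on $z$.

\step2{A special point} We may assume that $\alpha$ is simple. Take $h$ as in Lemma
\ref{special}, and put $y=\Mi(h)$ and $z_0=(\gamma_h,y)$. By Lemmas \ref{glue} and
\ref{node}, $\hat\RR_{z_0}$ is a power series ring over
\[
\hat\OO_{\Op_N,y}[[u_j,v_j]]/(u_jv_j-s_j),
\]
where $j$ runs over the nodes. For the node at $0$ we drop the index; there $s=u'v'$.

The $\phi$ which are non-regular at two different points form a set of codimension $4$ in
$\M_N$, and $\RR$ is finite and flat over $\M_N$. So at a prime of height at most $3$, at
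most one of the pairs $(u_j,v_j)$ vanishes. By Lemma \ref{opN}(b) and the Jacobian
criterion, such a prime is singular only if $u=v=u'=v'=0$. It then lies over
$\mathcal C_\alpha$. The module $\Sm^e$ over $\hat\RR_{z_0}$ is MCM of rank one, being free
or given by the matrix factorization (\ref{S}). Lemma \ref{para} now gives
$\FF_{z_0}\cong\Sm^e$.

\step3{$e\ne-$} Let $V=U_N/U_N\fn$. Every element of $U_N$ of weight $\beta>0$ lies in
$U_N\fn$. So $V$ is a quotient of $U_N$ as an $\RR$-module, and $S(t)$ acts on it as right
multiplication by $\HC(S(t))=\Mi(h)$. Consider the affine space
\[
\BB=\{(\phi,h')\in\M_N\times\HH_N\mid \phi\in\gamma_{h'}+\fn[\tau]\},
\]
which maps to $\Spec\RR$ by $(\phi,h')\mapsto(\phi,\Mi(h'))$. The action of $\RR$ on $V$
factors through $\OO(\BB)$, and $V$ is free over $\OO(\BB)$ by the PBW theorem. Let
$\hat\OO_\BB$ be the completion at $(\gamma_h,h)$. We obtain a surjection
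$\Sm^e\otimes\hat\OO_\BB\to\hat\OO_\BB$.

On $\BB$ the field $\phi$ is upper triangular, so $v=0$. By Lemma \ref{special}(c) we have
$u'=0$, and $v'$ is a non-zero function of $h'$. The function $u$ is a coordinate on the
fibres of $\BB\to\HH_N$, so $u,v'$ is a regular sequence. A homomorphism
$\Sm^-\otimes\hat\OO_\BB\to\hat\OO_\BB$ is a pair $(x_1,x_2)$ with $ux_1+v'x_2=0$. Its
image lies in the ideal $(u,v')$, so it is not surjective.

\step4{$e\ne0$} Let $\M_N^T=\M_N\cap\ft[\tau]$, and let $\bar\RR$, $\bar U$, $\bar V$ be
the restrictions of $\RR$, $U_N$, $V$ to $\M_N^T$. Thus we set the $p$-th powers of all
root vectors equal to zero. The module $\bar U$ is graded by the weights of $T$, and $\RR$
preserves the grading. By the PBW theorem the lowest weight space of $\bar U$ maps
isomorphically onto that of $\bar V$, which is free of rank one over $\OO(\HH_N)$. So
$\OO(\HH_N)$ is a direct summand of the $\bar\RR$-module $\bar U$.

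Let $\Lambda$ be the completion of $\bar\RR$ at $z_0$; it has dimension $Nr$. Suppose that
$e=0$. Then $\bar U\otimes\Lambda$ is free, and hence so is its summand
$\hat\OO_{\HH_N,h}$. Thus $\Lambda$ embeds into this domain, in which $v'\ne0$. It follows
that $\dim\Lambda/(v')<Nr$.

On the other hand, $\Spec\Lambda$ is cut out of the completion of $\M_N^T\times\Op_N$ by
the $\dim\A_N$ equations $\chi(\gamma)=\pi(y)$. The function $s$ is a local coordinate on
$\A_N$, and it vanishes on $\chi(\M^T_N)$. So we can take $u'v'=0$ as one of these
equations. Replacing it by $v'=0$, we find $\dim\Lambda/(v')\ge Nr$. This is a
contradiction, and therefore $e=+$. \qed

\section{Comparison between $U_N$ and $\Pb$}

\begin{thm}\label{CM}
The sheaf $\Pb$ is maximal Cohen--Macaulay and is flat over $\M$ and over $\cM$.
\end{thm}
\pf The second assertion follows from the first, since $Y$ is flat over the smooth stacks
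$\M$ and $\cM$.

\step1{Reduction modulo $p$} Spread out all data, together with the isomorphisms of Lemma
\ref{square}, over a finitely generated subring of $\C$. After localizing this ring, the
following holds on each geometric closed fibre. The characteristic is large, the
smoothness, flatness and codimension statements of Sections 1 and 2 remain true, $Y$ is
normal, and $\Pb$ is reflexive of rank one. The proof of Proposition \ref{classP} then
applies to the fibre. The Cohen--Macaulay property of fibres is constructible, so it
suffices to prove the theorem for these fibres. From now on we work over $k=\bar\F_p$.

Let $(E,\check E)$ be a closed point of $Y$. Let $R$ and $\OO$ be the completed local
rings of \'etale charts of $\cM$ at $\check E$ and of $Y$ at $(E,\check E)$. Let $x_i$ be
the zeros of the discriminant of $E$ on $X$. We choose different $c_i\in k$, identify the
formal disc at $x_i$ with the one at $\tau=c_i$, and trivialize $K_X$ and the bundles
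there. Put $\Lambda=\prod_iR[[\tau-c_i]]$. The universal deformation of $\check E$ gives
$\check\phi\in\cg(\Lambda)$, with characteristic $a_R$. We have
$\disc(a_R)=\text{unit}\cdot d$ for a monic $d\in R[\tau]$ whose reduction has only the
zeros $c_i$. Put $D=d^2\prod_i(\tau-c_i)$.

\step2{Choice of an oper} By Proposition \ref{oper} there are opers over $R$ on the discs
at the $c_i$ with Higgs field $\check\phi$. Take an even $N\ge\max(4p,\,p\deg D)$. By
division with remainder there is $y\in\Op_N(R)$ which is congruent to all of them modulo
$D(t^p)$. The $p$-curvature of $y$ is conjugate to $\check\phi(t^p)$ modulo $D(t^p)$. In
particular $a'=\pi(y)\in\A_N(R)$ satisfies $a'\equiv a_R\bmod D$.

\step3{Choice of a polynomial Higgs field} Lemma \ref{flow} identifies the local Higgs
fields at the $c_i$ which have characteristic $a_R$ with those which have characteristic
$a'$. Apply it to the local Higgs fields of $E$. By Lemma \ref{MN}(c), the resulting local
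Higgs fields come from some $\phi\in\M_N(k)$ which is regular outside the $c_i$. Let $z$
be the closed point of $\Spec\RR$ given by $\phi$ and the reduction of $y$. Let $\OO'$ be
the completed local ring of $\M_N\times_{\A_N}\Spec R$ at $\phi$.

By Lemma \ref{glue}, $\OO$ and $\OO'$ are power series rings over one and the same hull
$H$. Consider the composite
\[
\theta:\hat\RR_z\longrightarrow\OO'\longrightarrow H\longrightarrow\OO ,
\]
where the middle map sets the variables equal to zero. Put
$\FF=\FF_z\otimes_{\hat\RR_z}\OO$. By Proposition \ref{rankone}, $\FF_z$ is flat over
$\Op_N$ and its closed fibre is MCM. So $\FF_z\otimes\OO'$ is flat over the regular ring
$R$ with the same closed fibre, and is therefore MCM. Division by the variables and
adjunction of variables preserve this property. Hence $\FF$ is MCM.

By construction, the two Higgs fields pulled back along $\theta$ agree with the universal
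Higgs fields over $\OO$ modulo $d$, up to conjugacy. For $\cG$ this is meant after the
substitution $\tau=t^p$. The pulled back polynomial Higgs field is regular outside
$\{d=0\}$.

\step4{End of the proof} The generic point of $\Spec\OO$ maps to a point of $\Spec\RR$ at
which the polynomial Higgs field is everywhere regular. There $\RR$ is regular and $U_N$
is locally free of rank $m$. So $\FF$ has rank one.

Let $\mathfrak p$ be a prime of $\OO$ of height at most $3$. If $\OO_{\mathfrak p}$ is
regular, then $\FF$ and $\Pb$ are both invertible at $\mathfrak p$. Otherwise
$\mathfrak p$ is a conifold point as in Proposition \ref{classP}. By Step 3 it maps to a
point of some $\mathcal C_\alpha$. By Lemma \ref{node}(b), $\theta$ preserves $u,v,u',v'$
up to units. Theorem \ref{classU}, applied over an algebraic closure of the residue field
of $\mathfrak p$, shows that $\FF$ has class $\Sm^+$ at $\mathfrak p$. The class of $\Pb$
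is $\Sm^\varepsilon$, with $\varepsilon$ independent of $\mathfrak p$. By Lemma
\ref{para}, $\Pb\otimes\OO$ is isomorphic to $\FF$ or to its dual. As $\OO$ is Gorenstein,
both are MCM. \qed

\section{Comparison between $\cM$ and $\M$}

We return to the field $\C$. Let $\FM:D^b(\cM)\to D^b(\M)$ be the integral transform with
kernel $\Pb$. For a point $e:\Spec\C\to\cM_a$, let $\PP_e=\FM(e_*\C)$ be the restriction of
$\Pb$. By Theorem \ref{CM} it is an MCM sheaf of rank one on $\M_a$. It is invertible if
$e$ is regular.

\begin{lemma}\label{support}
Let $e_1,e_2\in\cM_a$. The points $b\in\cP_a$ with $R\Hom_\M(\PP_{e_1},\PP_{be_2})\ne0$ lie
in finitely many cosets of $\cP_a^\aff$.
\end{lemma}
\pf The cohomology sheaves of the derived restriction of $\PP_{e_1}$ from $\M$ to $\M_a$
are sums of copies of $\PP_{e_1}$. So for such a point $b$, one of the finite dimensional
spaces $V=\Ext^j_{\M_a}(\PP_{e_1},\PP_{be_2})$ is non-zero.

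Let $L_e$ be the restriction of $\PP_e$ to $P_a$. By Lemma \ref{square}(a), the pull-back
of $\PP_e$ under the action map is $L_e\boxtimes\PP_e$. Flat base change gives
\[
V\otimes\OO\cong V\otimes L_{e_1}^{-1}\otimes L_b\otimes L_{e_2}\qquad\text{on }P_a .
\]
Taking determinants, we see that $L_{e_1}^{-1}\otimes L_b\otimes L_{e_2}$ is torsion. So
$L_{b/b'}$ is torsion for any two such points $b,b'$. By Lemma \ref{square}(b), the
$\check T$-bundle attached to $b/b'$ is torsion on the smooth part of $\tilde X_a$. Only
countably many $\check T$-bundles on the normalization have this property. By
(\ref{facts})(b) our set lies in countably many cosets. It is closed, so finitely many
suffice. \qed

\begin{thm}\label{main}
The functor $\FM$ is an equivalence. For every $a\in\A$, the restriction of $\Pb$ induces
an equivalence $D^b(\cM_a)\to D^b(\M_a)$.
\end{thm}
\pf Both stacks are smooth of dimension $2n$ with trivial canonical bundle. So the left
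and right adjoints of $\FM$ agree; call this functor $\FM'$. Let $\Psi$ be the kernel of
$\FM'\FM$ on $\cM\times\cM$, with the counit $\Psi\to\Delta_*\OO$. By Theorem \ref{DP} the
counit is an isomorphism over $\A^\diamond$. The derived fibre of $\Psi$ at $(e_1,e_2)$ is
dual to $R\Hom_\M(\PP_{e_1},\PP_{e_2})$. Since the $\PP_e$ are sheaves, $\Psi$ has
Tor-amplitude in $[-2n,0]$.

\step1{$\Psi$ is a Cohen--Macaulay sheaf} Let $Z$ be a component of the support of $\Psi$.
It lies in $\cM\times_\A\cM$. Let $S$ be its image in $\A$, let $a\in S$ be general, and
put $\delta=\delta(a)$. The map
\[
\cP_a\times\cM_a\times\cM_a\longrightarrow\cM_a\times\cM_a,\qquad
(b,e_1,e_2)\mapsto(e_1,be_2),
\]
is smooth and surjective, of relative dimension $n$. By Lemma \ref{support}, the inverse
image of $Z_a$ has fibres of dimension at most $\delta$ under the projection to
$(e_1,e_2)$. So $\dim Z_a\le n+\delta$, and $\dim Z\le2n$ by (\ref{facts})(c).

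A complex of vector bundles of length $2n$ on a smooth variety which is exact outside
codimension $2n$ is a resolution. Hence $\Psi$ is a Cohen--Macaulay sheaf of pure
dimension $2n$, and its fibres are dual to the spaces $\Hom(\PP_{e_1},\PP_{e_2})$. In
particular all the inequalities above are equalities, and $S$ has codimension $\delta$. If
$\delta=0$, then $Z$ is the image of the diagonal.

Suppose that $\delta>0$. The inverse image of $Z_a$ dominates a component of
$\cM_a\times\cM_a$, with fibres of dimension $\delta$. As $\cP_a$ is dense in $\cM_a$,
there is a coset of $\cP_a^\aff$ all of whose points $b$ satisfy $H^0(\M_a,\PP_b)\ne0$.
The line bundles $\PP_b$ are numerically trivial, and the $\M_a^i$ are proper, connected
and reduced. So each of these $\PP_b$ is trivial on some $\M_a^i$. For fixed $i$, this
condition defines a closed subgroup of $\cP_a$. The coset is irreducible, so we conclude:
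\begin{itemize}
\item[$(*)$] There is an $i$ such that $\PP_b$ is trivial on $\M_a^i$ for all
$b\in\cP_a^\aff$.
\end{itemize}

\step2{The case $\delta=1$ does not occur} In this case $\M_a^i$ is integral, and
Proposition \ref{classP} applies to $a$. Let $e$ be regular. Its orbit under $\cP_a^\aff$
is an affine curve which is closed in $\cP_a$. So the closure of the orbit in $\cM_a$
contains a non-regular point $e_0$. By $(*)$ and semicontinuity there are non-zero maps
$\PP_e\to\PP_{e_0}\to\PP_e$ on $\M_a^i$. Both sheaves are torsion free of rank one, so the
composite is a non-zero scalar. Hence $\PP_{e_0}\cong\PP_e$ is invertible on $\M_a^i$. But
$\M_a^i$ contains a non-regular point $E_0$, since $P_a$ permutes the $\M_a^i$
transitively. At $(E_0,e_0)$ the sheaf $\Pb$ has class $\Sm^\varepsilon$ and needs two
generators. This is a contradiction.

\step3{Splitting off the diagonal} Let $Z'$ be the union of the components of the support
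other than the diagonal. By Step 2 it lies over $\{\delta\ge2\}$, so it meets the diagonal
in codimension at least $2$. As $\Psi$ is Cohen--Macaulay, we get
$\Psi=\Psi_0\oplus\Psi'$, with $\Psi_0$ supported on the diagonal and $\Psi'$ on $Z'$. The
counit kills $\Psi'$, and it is injective on $\Psi_0$ because it is generically an
isomorphism.

Let $e$ be regular with $\Aut(e)=Z(\cG)$. The fibre of the counit at $(e,e)$ is dual to
\[
\C[Z(\cG)]\longrightarrow\Hom(\PP_e,\PP_e)=H^0(\M_a,\OO)=\C^{\pi_1(G)} .
\]
This map is bijective by the last assertion of Theorem \ref{DP}. The remaining points $e$
form a set of codimension at least $2$, because a symplectic automorphism of finite order
is never a reflection. So $\Psi_0\to\Delta_*\OO$ is an isomorphism in codimension one.
Both sheaves are Cohen--Macaulay, so it is an isomorphism.

\step4{$\FM$ is fully faithful} Suppose that $Z'\ne\emptyset$. Choose $a$ as in $(*)$ and
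a regular point $e\in\cM_a$. For $b\in\cP_a^\aff$ with $b\ne1$, the point $(e,be)$ lies in
the support of $\Psi$ and not on the diagonal. So it lies in $Z'$, and hence so does
$(e,e)$. By Step 3, the fibre of $\Psi$ at $(e,e)$ has dimension greater than
$|\Aut(e)|\ge|\pi_1(G)|$. But it is dual to $H^0(\M_a,\OO)$, which has dimension
$|\pi_1(G)|$. Hence $\Psi'=0$, and $\FM$ is fully faithful.

\step5{End of the proof} As the two adjoints agree, $D^b(\M)$ is the orthogonal direct sum
of the image of $\FM$ and the kernel of $\FM'$. By Theorem \ref{DP}, the objects of this
kernel are supported over $\A\setminus\A^\diamond$. No non-zero direct summand of a vector
bundle has such a support. So all vector bundles lie in the image. They generate
$D^b(\M)$ by (\ref{facts})(a), and $\FM$ is an equivalence.

The kernel of $\FM'$ is, up to a shift, the dual of $\Pb$. It is MCM too, hence flat over
both factors. Therefore both kernels restrict to adjoint functors between $D^b(\cM_a)$ and
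$D^b(\M_a)$. These functors, and their adjunction maps, are compatible with the direct
images from the fibres. The direct images are conservative, so the adjunction maps on the
fibres are isomorphisms. \qed

\begin{cor}[Duality for $\mathrm{SO}_{2r+1}\leftrightarrow\mathrm{Sp}_{2r}$]\label{BC}
For every elliptic characteristic $a$, the Hitchin fibres of $\mathrm{SO}_{2r+1}$ and of
$\mathrm{Sp}_{2r}$ over $a$ have equivalent bounded derived categories of coherent
sheaves. The equivalence is given by a maximal Cohen--Macaulay sheaf of rank one on their
product.
\end{cor}
\pf Apply Theorems \ref{CM} and \ref{main} to $G=\mathrm{SO}_{2r+1}$. \qed

\end{document}
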